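\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boF}{\mathcal{F}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\boR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Soliton resolution and stability of multi-solitons in the energy space for the one-dimensional Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
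We prove that every finite-energy solution of the one-dimensional Gross-Pitaevskii equation resolves into solitons and a remainder. The local energy of the remainder tends to zero uniformly on the line, and its total energy in any subsonic cone tends to zero. No smallness, decay or spectral assumption is made. We also prove that multi-solitons are orbitally stable in the energy space for all positive and negative times, with a linear bound. This covers chains of solitons in any order, the black soliton included.
\end{abstract}

\section{Introduction}

This paper deals with the long-time behaviour of the Gross-Pitaevskii equation
\begin{equation}
\label{GP}\tag{GP}
i q_t + q_{xx} + 2 q (1 - |q|^2) = 0, \qquad (x,t) \in \R^2,
\end{equation}
in the energy space
$$\boE := \Big\{ p \in H^1_{\rm loc}(\R,\C) : E(p) := \int_\R e(p) < \infty \Big\}, \qquad e(p) := |p'|^2 + (1 - |p|^2)^2.$$
A function in $\boE$ is bounded in terms of its energy, and its modulus tends to $1$ at infinity. Set $Z^k := \{p \in L^\infty : p' \in H^{k-1}\}$. Each datum $q_0 \in \boE$ gives rise to a unique solution $q \in C(\R, Z^1)$, whose energy is constant. The flow is continuous for the $Z^1$ norm and preserves each $Z^k$ (see \cite{Zhidkov, Gallo, Gerard}). The word \emph{solution} always refers to this class.

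Zakharov and Shabat \cite{ZS} integrated \eqref{GP} by inverse scattering and found its multi-solitons. B\'ethuel, Gravejat and Smets \cite{BGS14} proved that a chain of solitons is stable in the energy space for positive times, provided the speeds are distinct and non-zero and the solitons are well-separated and ordered by speed.\footnote{The unknown in \cite{BGS14} is $\Psi(x,t) = q(x/\sqrt2, t/2)$, and the speed there is $c = \sqrt2 \la$ in the notation below.} They left open the stability in both directions of time. They also recalled the conjecture that every finite-energy solution splits into solitons and a vanishing tail. Our purpose is to prove these two statements.

\subsection{Solitons and distances in the energy space}

The solitons of \eqref{GP} are the solutions $U_\la(x - 2\la t)$, where $-1 < \la < 1$ and
$$U_\la(x) := \ka \tanh(\ka x) + i\la, \qquad \ka = \ka(\la) := \sqrt{1 - \la^2}, \qquad E_\la := E(U_\la) = \tfrac83 \ka^3.$$
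The speed of sound is $2$. The black soliton $U_0$ is the only one which vanishes. A \emph{chain} is a product $\prod_j U_{\la_j}(\cdot - a_j)$.

The energy does not control the phase over long distances. Given an interval $I$, we therefore set
$$d_I(p,q) := \inf \big\{ \|\theta'\|_{L^2(I)} + \|h\|_{H^1(I)} : q = e^{i\theta}(p + h) \text{ on } I, \ \theta \text{ real} \big\}, \qquad d := d_\R.$$
Near a chain with no black soliton, $d$ is equivalent to the $H^1 \times L^2$ distance between the hydrodynamical variables $(1 - |q|^2, \partial_x \arg q)$ used in \cite{BGS14}: take for $\theta$ the difference of the phases. Unlike that distance, $d$ allows for zeros. We also use
$$d_\infty(p,q) := \sup_{y \in \R} \, \inf_{|\omega| = 1} \|q - \omega p\|_{H^1(y-1,y+1)}.$$

\subsection{The Lax operator and the multi-solitons}

For $p \in \boE$, the Lax operator
$$L_p := \begin{pmatrix} -i\partial_x & ip \\ -i\bar p & i\partial_x \end{pmatrix}$$
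is self-adjoint with domain $H^1(\R,\C^2)$. Its spectrum in $(-1,1)$ is a discrete set $\Lambda(p)$ of simple eigenvalues. The eigenfunctions may be taken of the form $(u, \bar u)$, where
\begin{equation}
\label{eq:u}
u' = i\la u + p\bar u.
\end{equation}
We also call $u$ an eigenfunction. We normalize it by $\|u\|_{L^2} = 1$, and we call \emph{center} of $\la$ the point $a$ at which $\int_{-\infty}^a |u|^2 = 1/2$. For $p = U_\la$, the function $u$ is a real multiple of $i\sech(\ka x)$.

If $\la \in (-1,1) \setminus \Lambda(p)$, let $u \neq 0$ be a solution of \eqref{eq:u} in $L^2(0,\infty)$. It is unique up to a real factor. For $a \in \R$, we define the Darboux transform
$$D_{\la,a}\, p(x) := p(x) + \frac{u(x)^2}{\int_x^\infty |u|^2 + \int_a^\infty |u|^2}.$$
The $N$-solitons with distinct parameters $\boldsymbol\la = (\la_1, \dots, \la_N)$ are the elements of
$$\boM_{\boldsymbol\la} := \big\{ D_{\la_N,b_N} \cdots D_{\la_1,b_1}\, \omega : b \in \R^N, \ \omega \in \C, \ |\omega| = 1 \big\}.$$
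This is the classical dressing construction of the solutions in \cite{ZS}. By Proposition \ref{prop:darboux} below, $p \in \boM_{\boldsymbol\la}$ if and only if all the $\la_j$ lie in $\Lambda(p)$ and $E(p) = \sum E_{\la_j}$.

\subsection{Statement of the main results}

Given a solution $q$, we list the finite or infinite set $\Lambda(q_0)$ as $\la_1, \la_2, \dots$, with $|\la_j|$ non-decreasing. If it has exactly $N$ elements, we put $\la_{N+1} := 1$, so that $\ka(\la_{N+1}) = 0$.

\begin{theorem}
\label{thm:res}
Let $q$ be any solution of \eqref{GP} with finite energy. Then $\Lambda(q(t)) = \Lambda(q_0)$ for all $t$, and $\sum_j E_{\la_j} \le E(q_0)$. The center $a_j(t)$ of $\la_j$ is of class $C^1$, and
$$a_j(t) = 2\la_j t + O(|t|^{1/2}), \qquad a_j'(t) \to 2\la_j, \qquad \text{as } t \to \pm\infty.$$
Let $0 \le N \le \#\Lambda(q_0)$ be finite, and set $S_N(t) := \prod_{j \le N} U_{\la_j}(\cdot - a_j(t))$. Then
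\begin{equation}
\label{eq:unif}
\limsup_{t \to \pm\infty} d_\infty \big( S_N(t), q(t) \big) \le 4 \ka(\la_{N+1})^2,
\end{equation}
and, for every $0 < v < 2|\la_{N+1}|$,
\begin{equation}
\label{eq:cone}
\lim_{t \to \pm\infty} d_{(-v|t|, v|t|)} \big( S_N(t), q(t) \big) = 0.
\end{equation}
\end{theorem}

If there are exactly $N$ eigenvalues, the limit in \eqref{eq:unif} is zero and \eqref{eq:cone} holds for all $v < 2$. If there are infinitely many, then $\ka(\la_N) \to 0$, so that $d_\infty(S_{N(t)}(t), q(t)) \to 0$ when $N(t) \to \infty$ slowly enough. Since the energy is conserved, \eqref{eq:cone} cannot hold on the whole line unless $q_0$ is an exact $N$-soliton.

\begin{theorem}
\label{thm:stab}
Let $\la_1, \dots, \la_N \in (-1,1)$ be distinct, and let $\ka_* := \min \ka(\la_j)$. There exist positive numbers $\alpha_*$, $L_*$ and $A_*$, depending only on $\boldsymbol\la$, with the following properties.
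\begin{itemize}
\item[(i)] If $\alpha := d(\boM_{\boldsymbol\la}, q_0) \le \alpha_*$, then
$$d\big( \boM_{\boldsymbol\la}, q(t) \big) \le A_* \alpha \qquad \text{for all } t \in \R.$$
Moreover, $\Lambda(q_0)$ contains points $\mu_1, \dots, \mu_N$ with $|\mu_j - \la_j| \le A_*\alpha$, and its other points $\mu$ satisfy $E_\mu \le A_*\alpha^2$.
\item[(ii)] In the situation of (i), let $a_j(t)$ be the center of $\mu_j$. At any time at which the mutual distances of the centers are at least $L \ge L_*$,
$$d\Big( \prod_{j} U_{\la_j}(\cdot - a_j(t)), q(t) \Big) + \sum_j |a_j'(t) - 2\la_j| \le A_* \big( \alpha + e^{-\ka_* L/10} \big).$$
\item[(iii)] Let $a_1^0, \dots, a_N^0$ be points in any order, at mutual distances at least $L^0 \ge L_*$. If $\alpha^0 := d(\prod_j U_{\la_j}(\cdot - a_j^0), q_0) \le \alpha_*$, then $\alpha \le A_*(\alpha^0 + e^{-\ka_* L^0/2})$ and $|a_j(0) - a_j^0| \le 1$.
\end{itemize}
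\end{theorem}

Theorem \ref{thm:stab} contains the main theorem of \cite{BGS14}. Indeed, if the $a_j^0$ are ordered like the speeds, then (ii), (iii) and a continuity argument show that the centers move apart for $t \ge 0$, so that (ii) applies at all positive times. In our units the error term of \cite{BGS14} is $e^{-2\ka_* L^0/33}$. For other orderings the solitons collide, and (i) controls the solution through the collisions.

Together, the two theorems give the asymptotic stability of every multi-soliton. A perturbation of size $\alpha$ converges strongly to a chain of $N$ solitons in the cone $|x| \le (2 - C\alpha^{4/3})|t|$.

Let us compare with earlier work. A single soliton is orbitally stable \cite{Lin, BGSS, GZ} and asymptotically stable \cite{BGS15, GS}. The convergence in \cite{BGS15} is weak. Holmer and Malik \cite{HM} recently made it strong on bounded intervals when $\la \neq 0$. Berthoumieu has treated ordered and separated chains for general nonlinearities (see \cite{Bert} and the account in \cite{HM}). All these results are perturbative. For large data, Vartanian \cite{Vart} and Cuccagna and Jenkins \cite{CJ} obtained precise asymptotics by Riemann-Hilbert methods, and \cite{CJ} deduces a stability theorem for multi-solitons. These works require weighted decay and additional regularity, whereas data in $\boE$ need not even have limits at infinity.

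For other equations, stability of multi-solitons uniformly in time is due to Killip and Vi\c{s}an \cite{KV22} (Korteweg-de Vries) and to Koch and Tataru \cite{KT} (focusing cubic Schr\"odinger). The closest analogue of Theorem \ref{thm:res} concerns the Benjamin-Ono equation: see Gassot, G\'erard and Miller \cite{GGM} and, for data without decay, Badreddine, Killip and Vi\c{s}an \cite{BKV}. Their proofs rest on an explicit formula for the solution, which has no counterpart in our argument.

\begin{remark}
Theorem \ref{thm:res} gives no rate of decay and no asymptotic profile for the remainder. The constants in Theorem \ref{thm:stab} depend on the gaps between the speeds, and we do not treat the stability of chains with equal speeds. Both proofs use integrability, unlike the one in \cite{BGS14}.
\end{remark}

\subsection{Elements in the proofs}

The Darboux transform removes one eigenvalue together with exactly the energy of one soliton. Thus $E - \sum E_{\mu_j}$ is a conserved quantity which measures the squared distance to the multi-solitons, and this gives Theorem \ref{thm:stab}. The main point in Theorem \ref{thm:res} is that the reflection coefficient oscillates faster and faster as time grows. Any limit of translates of the solution is therefore reflectionless. Distinct eigenvalues travel at distinct speeds, so such a limit has at most one eigenvalue, and it must be a constant or a soliton. We now make this precise.

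\renewcommand{\thesubsubsection}{\Alph{subsubsection}}
\subsubsection{Adding and removing a soliton}

The transform $D_{\la,a}$ is the double commutation method for Dirac operators (see \cite{Teschl}). For the use of such transforms in stability problems, see \cite{MP, KT}. In the next two statements, the constants depend only on an upper bound for $E(p)$ and on a lower bound for the distance from $\la$ to $\Lambda(p) \cup \{\pm1\}$.

\begin{prop}
\label{prop:darboux}
Let $p \in \boE$, $\la \in (-1,1) \setminus \Lambda(p)$ and $a \in \R$. Then $\tilde p := D_{\la,a}p$ belongs to $\boE$, and
$$\Lambda(\tilde p) = \Lambda(p) \cup \{\la\}, \qquad E(\tilde p) = E(p) + E_\la.$$
The center of $\la$ is $a$, and its eigenfunction satisfies $|\tilde u(x)|^2 \le C e^{-3\ka|x-a|/2}$. Conversely, any $\tilde p \in \boE$ with $\la \in \Lambda(\tilde p)$ is of this form, with $p = \tilde p - \tilde u^2/\int_{-\infty}^x |\tilde u|^2$.
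\end{prop}

Removing eigenvalues one at a time gives $\sum_{\la \in \Lambda(p)} E_\la \le E(p)$. With $u$ as in the definition of $D_{\la,a}p$, we set $\delta := \ka + u'/u$.

\begin{prop}
\label{prop:lip}
Let $p$, $\la$ and $a$ be as above.
\begin{itemize}
\item[(i)] If $\eps := d(p,q) + |\mu - \la|$ is small enough, then $\mu \notin \Lambda(q)$ and $d(D_{\la,a}p, D_{\mu,a}q) \le C\eps$.
\item[(ii)] If $I = (x_1,x_2)$ contains $a$, with $-\infty \le x_1 < x_2 < \infty$, and if $\ell \ge 0$, then
$$d_I\big( U_\la(\cdot - a), D_{\la,a}p \big) + \|\delta\|_{L^\infty(I)} \le C \Big( \int_{x_1}^{x_2 + \ell} e(p) \Big)^{1/2} + C e^{-\ka\ell/2}.$$
\end{itemize}
\end{prop}

\subsubsection{Minimizing properties of multi-solitons}

Fix $\boldsymbol\la$ as in Theorem \ref{thm:stab}. Given $\eps > 0$, we say that $p$ is \emph{$\eps$-minimal} if it has eigenvalues $\mu_1, \dots, \mu_N$ such that
$$|\mu_j - \la_j| \le \eps \qquad \text{and} \qquad \boR(p) := E(p) - \sum_{j \le N} E_{\mu_j} \le \eps^2.$$
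The other eigenvalues then satisfy $E_\mu \le \eps^2$. For small $\eps$, each $\mu_j$ is therefore at a fixed distance from the rest of the spectrum.

\begin{prop}
\label{prop:coer}
For $\eps$ small and $L$ large, the following holds with constants depending only on $\boldsymbol\la$.
\begin{itemize}
\item[(i)] If $d(\boM_{\boldsymbol\la}, p) < \eps$, then $p$ is $C\eps$-minimal.
\item[(ii)] If $p$ is $\eps$-minimal, then $d(\boM_{\boldsymbol\la}, p) \le C\eps$.
\item[(iii)] If moreover the centers $a_j$ of the $\mu_j$ are at mutual distances at least $L$, and $u_j$ are the eigenfunctions, then
$$d\Big( \prod_j U_{\la_j}(\cdot - a_j), p \Big) + \sum_j \Big| \Im \frac{u_j'}{u_j}(a_j) \Big| \le C \big( \eps + e^{-\ka_* L/10} \big).$$
\item[(iv)] A chain $S = \prod_j U_{\la_j}(\cdot - a_j^0)$ whose positions are at mutual distances at least $L$ is $Ce^{-\ka_* L/2}$-minimal. If $d(S,p) \le \eps$, the centers for $p$ satisfy $|a_j - a_j^0| \le 1$.
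\end{itemize}
\end{prop}

\subsubsection{Dynamics of the centers}

\begin{prop}
\label{prop:dyn}
Let $q$ be a solution. Then $\Lambda(q(t))$ does not depend on $t$. Let $\la$ belong to this set, with eigenfunction $u(t)$, and write $q(t) = D_{\la,a(t)}\, q^1(t)$. Then $q^1$ is a solution, $a$ is of class $C^1$, and
$$a'(t) - 2\la = 2\Im \frac{u_x}{u}(a(t),t) = 2\Im \delta(a(t),t), \qquad |a(t) - 2\la t| \le C(1 + |t|)^{1/2},$$
where $\delta(t)$ is associated with $q^1(t)$ and $\la$.
\end{prop}

\subsubsection{Limit profiles}

For $\Im\la > 0$, the solutions of $L_p\psi = \la\psi$ which are square integrable near $+\infty$, respectively $-\infty$, are pointwise proportional to $(1, f_+(x,\la))$, respectively $(f_-(x,\la), 1)$. The Weyl functions $f_\pm$ are holomorphic in $\la$ and bounded by $1$, so they have boundary values almost everywhere. We say that $p$ is \emph{reflectionless} if, for every $x$,
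$$f_+(x,\la) = \overline{f_-(x,\la)} \qquad \text{for almost every } \la \in \R \setminus [-1,1].$$

\begin{prop}
\label{prop:refl}
Let $q$ be a solution, and let $|x_k| + |t_k| \to \infty$. If $q(x_k + \cdot, t_k) \to p$ locally uniformly, then $p \in \boE$ and $p$ is reflectionless.
\end{prop}

For spatial translations of Jacobi and Schr\"odinger operators, the analogous statement is Remling's theorem \cite{Remling}, which builds on \cite{BP}. Kotani \cite{Kotani} extended it to the Korteweg-de Vries flow for a special class of data. Our proof is different from theirs. It may be viewed as a weak form of the steepest descent method of \cite{DZ}, in which the phase is only needed to leading order.

\begin{prop}
\label{prop:rigid}
Let $p \in \boE$ be reflectionless. If $\Lambda(p) = \emptyset$, then $p$ is a constant of modulus one. If $\Lambda(p) = \{\la\}$, then $p = \omega U_\la(\cdot - a)$ with $|\omega| = 1$ and $a \in \R$.
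\end{prop}

\begin{cor}
\label{cor:dich}
In Proposition \ref{prop:refl}, assume that $t_k \to +\infty$. Either $p$ is a constant of modulus one and $|x_k - a_j(t_k)| \to \infty$ for all $j$, or there is an index $j$ such that $a_j(t_k) - x_k \to a$ and $p = \omega U_{\la_j}(\cdot - a)$.
\end{cor}

\begin{proof}
Set $p_k := q(x_k + \cdot, t_k)$. Let $\la \in \Lambda(p)$, with eigenvector $\psi$. By dominated convergence, $(L_{p_k} - \la)\psi \to 0$ in $L^2$. Since $\Lambda(p_k)$ is a fixed discrete set of simple eigenvalues, $\la = \la_j$ for some $j$, and the eigenvectors of $L_{p_k}$ converge to $\psi$ in $L^2$ up to phases. Hence $a_j(t_k) - x_k$ tends to the center of $\la$.

Conversely, suppose that $a_j(t_k) - x_k$ has a bounded subsequence. The exponential bound in Proposition \ref{prop:darboux} and the Ascoli theorem then produce an eigenfunction of $p$ for $\la_j$.

By Proposition \ref{prop:dyn}, $|a_j(t) - a_l(t)| \to \infty$ for $j \neq l$. Thus $p$ has at most one eigenvalue, and Propositions \ref{prop:refl} and \ref{prop:rigid} apply.
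\end{proof}

\subsubsection{Escape of the energy}

\begin{prop}
\label{prop:escape}
Let $q$ be a solution.
\begin{itemize}
\item[(i)] The family $\{q(y + \cdot, t) : (y,t) \in \R^2\}$ is relatively compact in $H^1_{\rm loc}(\R)$.
\item[(ii)] If a compact interval $V \subset (-2,2)$ contains none of the speeds $2\la_j$, then $\int_{tV} e(q(t)) \to 0$ as $t \to +\infty$.
\end{itemize}
\end{prop}

Assertion (i) also follows from the conserved energies of Koch and Liao \cite{KL}, which are used for this purpose in \cite{HM}. We prove it from a local conservation law, in the spirit of \cite{KV19}, because (ii) requires the local form. The other ingredient in (ii) is the monotonicity of the momentum from \cite{BGS14}.

\subsubsection{Proofs of Theorems \ref{thm:res} and \ref{thm:stab} completed}

We use freely the elementary properties of $d_I$ listed in Subsection \ref{sub:dist}.

\begin{proof}[Proof of Theorem \ref{thm:res}]
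Since $\bar q(x,-t)$ is also a solution, we only consider $t \to +\infty$. In view of Propositions \ref{prop:darboux} and \ref{prop:dyn}, it remains to prove \eqref{eq:unif}, \eqref{eq:cone} and the convergence of $a_j'$.

Let $t_k \to +\infty$ and $y_k \in \R$. By Proposition \ref{prop:escape}(i), we may assume that $q(y_k + \cdot, t_k)$ and $S_N(y_k + \cdot, t_k)$ converge in $H^1_{\rm loc}$. By Corollary \ref{cor:dich}, the two limits agree up to a constant phase, unless the first is a soliton $\omega U_{\la_j}(\cdot - a)$ with $j > N$. In that case the second is constant. Since $|U_\la'| = 1 - |U_\la|^2 \le \ka^2$, we have $d_\infty(1, U_\la) \le 4\ka^2$, and \eqref{eq:unif} follows.

Next, let $V \subset (-2,2)$ be a compact interval with non-empty interior. If $V$ contains no speed $2\la_j$, Proposition \ref{prop:escape}(ii) gives $d_{tV}(1, q(t)) \to 0$. Suppose that $V$ contains exactly one speed $2\la_j$, located in its interior, and write $q = D_{\la_j,a_j(t)}\, q^1$. Proposition \ref{prop:escape}(ii) applies to the solution $q^1$ on an interval slightly larger than $V$. Proposition \ref{prop:lip}(ii), with $\ell$ a small multiple of $t$, then yields
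$$d_{tV}\big( U_{\la_j}(\cdot - a_j(t)), q(t) \big) + \|\delta(t)\|_{L^\infty(tV)} \to 0.$$
In particular, $a_j'(t) \to 2\la_j$.

Finally, cover $[-v,v]$ by finitely many intervals of these two types, contained in $(-2|\la_{N+1}|, 2|\la_{N+1}|)$, in such a way that consecutive ones overlap and the overlaps contain no speed. On each $tV$, the chain $S_N(t)$ is exponentially close in $H^1$ to the corresponding constant or soliton, up to a constant phase. We obtain \eqref{eq:cone} by gluing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
The energy and the eigenvalues are conserved, so $\eps$-minimality is preserved by the flow. Assertion (i) follows from Proposition \ref{prop:coer}(i) at time $0$ and Proposition \ref{prop:coer}(ii) at time $t$. Assertion (ii) follows from Proposition \ref{prop:coer}(iii) and the formula for $a'$ in Proposition \ref{prop:dyn}. Assertion (iii) follows from Proposition \ref{prop:coer}(iv) and (ii).
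\end{proof}

\subsection{Outline of the paper}

Section \ref{sec:static} does not involve time and contains the proofs of Propositions \ref{prop:darboux}, \ref{prop:lip} and \ref{prop:coer}. In Section \ref{sec:dyn}, we follow the Weyl solutions along the flow and prove Proposition \ref{prop:dyn}. Section \ref{sec:limit} is devoted to Propositions \ref{prop:refl} and \ref{prop:rigid}, and Section \ref{sec:escape} to Proposition \ref{prop:escape}.

\numberwithin{equation}{section}
\section{Darboux transforms and minimizing properties}
\label{sec:static}

We write $X \lesssim Y$ for $X \le CY$, and we set $n := |p|^2 - 1$ and $J := \Im(\bar p p')$.

\subsection{Properties of the distances}
\label{sub:dist}

We consider functions of bounded energy and intervals of length at least $1$. Multiplication by $e^{i\theta}$ is bounded on $H^1(I)$ in terms of $\|\theta'\|_{L^2}$. Hence, at small distances, $d_I$ is symmetric and satisfies the triangle inequality up to constant factors. Directly from the definition,
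$$\|e(q)^{1/2}\|_{L^2(I)} \lesssim \|e(p)^{1/2}\|_{L^2(I)} + d_I(p,q).$$
If $\int_I e(p)$ is small, the polar form of $p$ gives $d_I(1,p)^2 \lesssim \int_I e(p)$.

For $\la$ and $\mu$ in a compact subset of $(-1,1)$, we have $d(U_\la, U_\mu) \lesssim |\la - \mu|$. It suffices to take a phase $\theta$ which is constant on each side of $[-1,1]$ and matches the limits at infinity.

Finally, we have the \emph{gluing} property. Assume that $I_1 \cap I_2$ contains a unit interval on which $|p| \ge 1/2$, and that $d_{I_1}(p,q)$ and $d_{I_2}(p,q)$ are small. Then $d_{I_1 \cup I_2}(p,q) \lesssim d_{I_1}(p,q) + d_{I_2}(p,q)$. Indeed, $e^{i(\theta_1 - \theta_2)} = (p + h_2)/(p + h_1)$ on the unit interval. So $\theta_1 - \theta_2$ is small there in $H^1$, modulo $2\pi$, and we interpolate between the two phases.

\subsection{Weyl solutions}

The equation $L_p\psi = \la\psi$ reads
\begin{equation}
\label{eq:laxx}
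\psi' = \begin{pmatrix} i\la & p \\ \bar p & -i\la \end{pmatrix} \psi.
\end{equation}
Its solutions satisfy $(|\psi_1|^2 - |\psi_2|^2)' = -2\Im\la\, |\psi|^2$. For bounded $\la$, the values of $|\psi|$ on a unit interval are all comparable. For real $\la$, the map $\psi \mapsto \psi^* := (\bar\psi_2, \bar\psi_1)$ preserves solutions.

The operator $L_p^2 - 1$ is the sum of $-\partial_x^2$ and of the square integrable potential $\big(\begin{smallmatrix} n & p' \\ \bar p' & n \end{smallmatrix}\big)$. So the essential spectrum of $L_p$ avoids $(-1,1)$, and constants have no eigenvalue there. We use the following standard fact of Weyl theory (see \cite{Weidmann}). For $\la$ in $\Omega := \C \setminus \{\la \in \R : |\la| \ge 1\}$, the solutions of \eqref{eq:laxx} which are square integrable near $+\infty$, or near $-\infty$, form a line depending holomorphically on $\la$.

Consequently, $f_\pm$ extend holomorphically across $(-1,1)$. There $|f_\pm| = 1$, and $\la \in \Lambda(p)$ if and only if $f_+f_- = 1$. For $\Im\la > 0$ and $\psi$ square integrable near $+\infty$,
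\begin{equation}
\label{eq:schur}
1 - |f_+(x)|^2 = \frac{2\Im\la}{|\psi_1(x)|^2} \int_x^\infty |\psi|^2 \gtrsim \Im\la.
\end{equation}
Replacing $p$ by $\bar p(-\cdot)$ turns $f_+(x)$ into $-f_-(-x)$, so statements on $f_+$ have counterparts for $f_-$.

If $p_k \to p$ boundedly and locally uniformly, the Weyl functions converge for $\Im\la > 0$. Indeed, any limit of $f_+[p_k](0)$ gives a solution for $p$ with $|\psi_2| \le |\psi_1|$ on $(0,\infty)$, and such a solution is square integrable.

Let $z := \sqrt{\la^2 - 1}$ be the branch on $\Omega$ with $\Im z > 0$, and note that $\Im z \ge |\Im\la|$. We set
$$g := i(z - \la), \qquad \delta := pf_+ - g = \frac{\psi_1'}{\psi_1} - iz.$$
For $\la \in (-1,1)$, we have $z = i\ka$ and $g = -\ka - i\la$, and $\delta$ is the function in Proposition \ref{prop:lip}. The Riccati equation
\begin{equation}
\label{eq:ricc}
f_+' = \bar p - 2i\la f_+ - pf_+^2
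\end{equation}
gives
\begin{equation}
\label{eq:delta}
\delta' + 2iz\delta + \delta^2 = n + p'f_+.
\end{equation}
With $h := f_+ - g\bar p = \bar p\delta - nf_+$, we rewrite this as
\begin{equation}
\label{eq:rho}
2iz\delta - n - igJ = \rho + \Big( \frac{gn}{2} - \delta \Big)', \qquad \rho := p'h - \delta^2, \qquad |\rho| \lesssim e(p) + |\delta|^2.
\end{equation}

\begin{lemma}
\label{lem:delta}
Let $\la \in \Omega$, with $\Im\la \ge 0$, be at distance at least $\gamma > 0$ from the spectrum of $L_p$. Then
$$|\delta(x)| \le \frac{C}{\gamma} \int_x^\infty e^{-(y-x)\Im z}\, e(p)^{1/2}(y)\, dy,$$
where $C$ depends only on upper bounds for $|\la|$ and $E(p)$. In particular, $\|\delta\|_{L^2} \le C/(\gamma\Im z)$ and $\delta \in H^1$.
\end{lemma}

\begin{proof}
Let $\chi$ be equal to $0$ on $(-\infty, x-1]$, equal to $1$ on $[x,\infty)$, and affine in between. The inequality $\gamma\|\chi\psi\|_{L^2} \le \|(L_p - \la)(\chi\psi)\|_{L^2}$ gives $\|\psi\|_{L^2(x,\infty)} \lesssim |\psi(x)|/\gamma$. Hence $|\psi_1(y)| \lesssim |\psi_1(x)|/\gamma$ for $y \ge x$. By \eqref{eq:delta}, $(\delta\psi_1 e^{izx})' = (n + p'f_+)\psi_1 e^{izx}$. Since $\delta$ is bounded, we may integrate from $x$ to $+\infty$, which gives the pointwise bound. The last assertions follow from Young's inequality and \eqref{eq:delta}.
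\end{proof}

\subsection{Adding and removing a soliton}

\begin{lemma}
\label{lem:alg}
Let $u \neq 0$ solve \eqref{eq:u} with $\la$ real, and let $\tau$ be a real primitive of $|u|^2$ which does not vanish. Set
$$\tilde p := p - \frac{u^2}{\tau}, \quad \tilde u := \frac u\tau, \quad \tilde\tau := -\frac1\tau, \quad s := \frac{|u|^2}{\tau}, \quad Q = A + iB := \frac{p\bar u}{u}.$$
Then $(\tilde p, \tilde u, \tilde\tau)$ satisfies the same assumptions, and the transformation applied to it gives back $p$. Moreover,
\begin{equation}
\label{eq:G}
e(\tilde p) - e(p) = G', \qquad G := 2s(1 - A^2 - B^2 - 2\la B - 2\la^2) + 2As^2 - \tfrac23 s^3.
\end{equation}
If $v$ solves \eqref{eq:u} for $(p,\mu)$, with $\mu \neq \la$ real, then
\begin{equation}
\label{eq:v}
\tilde v := v - \tilde u\, \frac{\Im(\bar uv)}{\mu - \la}
\end{equation}
solves it for $(\tilde p,\mu)$, and $\tilde v = 0$ only if $v = 0$.
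\end{lemma}

\begin{proof}
The first assertion follows by differentiation. So does \eqref{eq:v}, using $\Im(\bar uv)' = (\mu - \la)\Re(\bar uv)$. If $\tilde v = 0$, then $\bar uv$ is real, so $v = \tilde v = 0$.

For \eqref{eq:G}, write $u/\bar u = e^{i\varphi}$. Then
$$\varphi' = 2(\la + B), \quad s' = s(2A - s), \quad p = e^{i\varphi}Q, \quad \tilde p = e^{i\varphi}(Q - s), \quad |\tilde p|^2 = |p|^2 - s'.$$
Expanding, we find
$$e(\tilde p) - e(p) = \big[ 2s'(1 - A^2 - A' + s') \big] + \big[ s'(2\varphi'B - \varphi'^2 - 2B^2) - 2s\varphi'B' \big].$$
The first bracket is the derivative of $2s(1 - A^2) + 2As^2 - \frac23s^3$. The second is the derivative of $-2s(B^2 + 2\la B + 2\la^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:darboux}]
By Lemma \ref{lem:delta}, $\|\delta\|_{H^1} \lesssim 1$. With $e^{i\varphi} = u/\bar u$, we have
$$p = e^{i\varphi}(g + \delta), \qquad \varphi' = 2\Im\delta.$$
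For $y \ge x$, the Cauchy-Schwarz inequality gives
\begin{equation}
\label{eq:dichot}
\frac{|u(y)|^2}{|u(x)|^2} = \exp\Big( -2\int_x^y (\ka - \Re\delta) \Big) \lesssim e^{-\ka(y-x)}.
\end{equation}
Hence $T := \partial_x - 2(\ka - \Re\delta)$ is an isomorphism from $H^1$ to $L^2$, and $-T^{-1}$ has the kernel \eqref{eq:dichot} on $y \ge x$. The function $\sigma := |u|^2/\int_x^\infty |u|^2$ lies between two positive constants, and
\begin{equation}
\label{eq:sigma}
\frac1\sigma - \frac1{2\ka} = -\frac1\ka\, T^{-1}(\Re\delta).
\end{equation}
Thus $\|\sigma - 2\ka\|_{H^1} \lesssim 1$. Set $\Sigma(x) := \int_a^x \sigma$ and $b := 1/(1 + e^\Sigma)$.

We apply Lemma \ref{lem:alg} with $\tau = -\int_x^\infty |u|^2 - \int_a^\infty |u|^2$, after scaling $u$ so that the last integral is $1$. We obtain
\begin{equation}
\label{eq:form}
D_{\la,a}p = e^{i\varphi}(g + \delta + \sigma b), \qquad s = -\sigma b, \qquad \int_{-\infty}^x |\tilde u|^2 = 1 - b, \qquad |\tilde u|^2 = \sigma b(1 - b).
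\end{equation}
So $\tilde u$ is a normalized eigenfunction with center $a$. Its decay follows from $|\Sigma| \ge \frac32\ka|x - a| - C$.

At $\pm\infty$ we have $Q \to g$, while $s \to 0$ at $+\infty$ and $s \to -2\ka$ at $-\infty$. Therefore $G(+\infty) - G(-\infty) = \frac83\ka^3$, which gives the energy of $\tilde p$. Since $s$ is bounded, \eqref{eq:v} maps eigenfunctions to eigenfunctions, and so does the inverse transformation. This gives $\Lambda(\tilde p)$.

Conversely, let $\tilde u$ be a normalized eigenfunction of $\tilde p$, and apply Lemma \ref{lem:alg} with $\tilde\tau = \int_{-\infty}^x |\tilde u|^2$. Since $\tilde\tau(x) \ge \int_{x-1}^x |\tilde u|^2 \gtrsim |\tilde u(x)|^2$, the corresponding functions $s$ and $G$ are bounded. Hence $p := \tilde p - \tilde u^2/\tilde\tau$ belongs to $\boE$. The solution $u = \tilde u/\tilde\tau$ satisfies $\int_x^\infty |u|^2 = 1/\tilde\tau - 1$. It is square integrable near $+\infty$ but not near $-\infty$, so $\la \notin \Lambda(p)$. If $\tilde\tau(a) = 1/2$, then $D_{\la,a}p = p + u^2\tilde\tau = \tilde p$.
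\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lip}]
Let $b_0$ be the function $b$ corresponding to $\sigma \equiv 2\ka$. Since $g + 2\ka b_0 = -U_\la(\cdot - a)$, formula \eqref{eq:form} reads
\begin{equation}
\label{eq:r}
D_{\la,a}p = -e^{i\varphi}\big( U_\la(\cdot - a) - r \big), \qquad r := \delta + (\sigma - 2\ka)b + 2\ka(b - b_0).
\end{equation}
If two functions $\sigma$ and $\hat\sigma$ lie between two fixed positive constants on an interval $I \ni a$, the mean value theorem gives
\begin{equation}
\label{eq:b}
|b - \hat b| + |b' - \hat b'| \lesssim e^{-c|x-a|}\, \|\sigma - \hat\sigma\|_{L^\infty(I)} \quad \text{on } I.
\end{equation}

By Lemma \ref{lem:delta} and \eqref{eq:sigma},
$$|\delta(x)| + |\sigma(x) - 2\ka| \lesssim \int_x^\infty e^{-\ka(y-x)/2}\, e(p)^{1/2}(y)\, dy.$$
Moreover, $|\delta'| \lesssim |\delta| + e(p)^{1/2}$ and $|\sigma'| \lesssim |\delta| + |\sigma - 2\ka|$. We split the integral at $x_2 + \ell$. This bounds the norms of $\delta$ and $\sigma - 2\ka$ in $H^1(I)$ and $L^\infty(I)$ by the right-hand side of (ii). Assertion (ii) then follows from \eqref{eq:r} and \eqref{eq:b}.

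We turn to (i). We can write $q = e^{i(\theta + \varphi)}(g + \delta + h_1)$ with $\|\theta'\|_{L^2} + \|h_1\|_{H^1} \lesssim \eps$. Let $\hat g$ and $\hat\ka$ be the values of $g$ and $\ka$ at $\mu$. The number $\omega := \hat g/g$ has modulus one, and $\omega = 1 + O(\eps)$. For a real function $\xi \in H^1$, set
$$\hat\delta := \omega e^{-i\xi}(g + \delta + h_1) - \hat g = \delta + \omega(e^{-i\xi} - 1)(g + \delta + h_1) + (\omega - 1)\delta + \omega h_1.$$
We look for $\xi$ such that $\theta' + \varphi' + \xi' = 2\Im\hat\delta$, that is,
$$T\xi = -\theta' + 2\Im\big( \hat\delta - \delta + i\xi(g + \delta) \big).$$
The right-hand side is $O(\eps)$ in $L^2$ at $\xi = 0$. As a map from the ball of radius $R \le 1$ of $H^1$ to $L^2$, it has Lipschitz constant $O(\eps + R)$. The contraction principle gives a solution with $\|\xi\|_{H^1} + \|\hat\delta - \delta\|_{H^1} \lesssim \eps$.

We now have $q = e^{i\hat\varphi}(\hat g + \hat\delta)$, with $\hat\varphi' = 2\Im\hat\delta$. The function $\exp\big( i\hat\varphi/2 + \int_0^x (\Re\hat\delta - \hat\ka) \big)$ therefore solves \eqref{eq:u} for $(q,\mu)$. It decays at $+\infty$ and grows at $-\infty$. So $\mu \notin \Lambda(q)$, and $\hat\delta$ is the function $\delta$ of the pair $(q,\mu)$.

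Subtracting the two equations \eqref{eq:sigma} gives $\|(\hat\sigma - 2\hat\ka) - (\sigma - 2\ka)\|_{H^1} \lesssim \eps$. By \eqref{eq:b}, $\|\hat r - r\|_{H^1} \lesssim \eps$. Since $\|\hat\varphi' - \varphi'\|_{L^2} \lesssim \eps$ and $d(U_\la, U_\mu) \lesssim \eps$, assertion (i) follows from \eqref{eq:r}.
\end{proof}

\subsection{Minimizing properties of multi-solitons}

\begin{proof}[Proof of Proposition \ref{prop:coer}]
(i) Write $p = e^{i\theta}(p_* + h)$, with $p_* \in \boM_{\boldsymbol\la}$ and $\|\theta'\|_{L^2} + \|h\|_{H^1} \le \eps$. For real $s$, set $p_s := e^{is\theta}(p_* + sh)$. Conjugation by ${\rm diag}(e^{is\theta/2}, e^{-is\theta/2})$ turns $L_{p_s}$ into $L_{p_*} + sB$, where
$$B := \begin{pmatrix} \theta'/2 & ih \\ -i\bar h & \theta'/2 \end{pmatrix}, \qquad \|B(L_{p_*} - i)^{-1}\| \lesssim \eps.$$
By analytic perturbation theory for simple isolated eigenvalues \cite{Kato}, the $\la_j$ continue to holomorphic functions $\mu_j(s)$ on a disc $|s| \le c/\eps$, and $|\mu_j(s) - \la_j| \lesssim \eps|s|$. The energy $E(p_s)$ is a polynomial in $s$, in which the coefficient of $s^k$ is $O(\eps^k)$. Thus $s \mapsto \boR(p_s)$ extends to a holomorphic function on this disc, bounded independently of $\eps$. It vanishes at $0$, and it is non-negative for real $s$ by Proposition \ref{prop:darboux}. So the zero is at least double, and the Schwarz lemma gives $\boR(p_1) \lesssim \eps^2$.

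(ii) By Proposition \ref{prop:darboux}, $p = D_{\mu_N,b_N} \cdots D_{\mu_1,b_1}\, p^0$, with $E(p^0) = \boR(p) \le \eps^2$. Hence $d(1,p^0) \lesssim \eps$. Applying Proposition \ref{prop:lip}(i) $N$ times, we obtain $d(D_{\la_N,b_N} \cdots D_{\la_1,b_1}1, p) \lesssim \eps$.

(iii) Set $\eps' := \eps + e^{-\ka_*L/10}$. We may assume that $\ka(\mu_j) \ge 0.9\,\ka_*$ and, after relabelling, that $a_1 < \dots < a_N$. We prove the bound on $d$ by induction on $N$, the case $N = 0$ being clear.

Write $p = D_{\mu_1,a_1}p^1$, so that $p^1$ is $\eps$-minimal for $(\la_2, \dots, \la_N)$. By \eqref{eq:form},
$$|p - p^1| + |(p - p^1)'| \lesssim (1 + |\varphi'| + |\sigma'|)\, e^{-\ka_*(x - a_1)^+}.$$
By \eqref{eq:v}, eigenfunctions of $p^1$ are obtained from the $u_j$, $j \ge 2$, by corrections of size $O(|p - p^1|\,|u_j|)$. These corrections are $O(e^{-\ka_*L/2})$ in $L^2$. Since $|u_j|$ is bounded from below near $a_j$, the centers for $p^1$ are within $O(e^{-\ka_*L/2})$ of the $a_j$. By induction,
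$$d\Big( \prod_{j \ge 2} U_{\la_j}(\cdot - a_j), p^1 \Big) \lesssim \eps', \qquad \text{and therefore} \qquad \int_{-\infty}^{a_1 + 3L/4} e(p^1) \lesssim \eps'^2.$$
Proposition \ref{prop:lip}(ii), with $I = (-\infty, a_1 + L/2 + 1)$ and $\ell = L/4 - 1$, gives $d_I(U_{\la_1}(\cdot - a_1), p) \lesssim \eps'$. On $(a_1 + L/2, \infty)$, the function $p - p^1$ is $O(\eps')$ in $H^1$. The bound on $d$ follows by gluing.

Write now $p = e^{i\theta}(S + h)$, where $S$ is the chain and $\|\theta'\|_{L^2} + \|h\|_{H^1} \lesssim \eps'$. Let $\omega_j$ be the product of the limits of the other solitons on the side of $a_j$, and set
\begin{equation}
\label{eq:quasi}
v_j := i\,\omega_j^{1/2} e^{i\theta/2} \sech\big( \ka(\la_j)(\cdot - a_j) \big).
\end{equation}
Then $\|(L_p - \mu_j)(v_j, \bar v_j)\|_{L^2} \lesssim \eps'$. Since $\mu_j$ is simple and uniformly isolated, $u_j$ is $O(\eps')$-close in $H^1$ to a real multiple of $v_j$. At the point $a_j$, we have $p\bar v_j/v_j = -i\la_j + O(\eps')$. It remains to use the identity $\Im(u_j'/u_j) = \mu_j + \Im(p\bar u_j/u_j)$.

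(iv) The functions \eqref{eq:quasi}, with $\theta = 0$ and $a_j = a_j^0$, satisfy $\|(L_S - \la_j)(v_j, \bar v_j)\|_{L^2} \lesssim e^{-\ka_*L}$. So $S$ has eigenvalues within $O(e^{-\ka_*L})$ of the $\la_j$. Since $E(S) = \sum E_{\la_j} + O(e^{-\ka_*L})$, we get $\boR(S) \lesssim e^{-\ka_*L}$. If $d(S,p) \le \eps$, then (ii) and (i) show that $p$ is $C(\eps + e^{-\ka_*L/2})$-minimal. As above, its eigenfunctions are close in $L^2$ to multiples of the functions \eqref{eq:quasi}, and this locates the centers.
\end{proof}

\section{Dynamical properties}
\label{sec:dyn}

\subsection{Evolution of the Weyl solutions}

Let $q$ be a solution. When $q$ is smooth, \eqref{GP} is the compatibility condition between \eqref{eq:laxx}, with $p = q(t)$, and
\begin{equation}
\label{eq:laxt}
\psi_t = -2\la\psi_x + i \begin{pmatrix} -n & q_x \\ -\bar q_x & n \end{pmatrix} \psi.
\end{equation}
Let $M(x,t,\la)$ be the common matrix solution with $M(0,0,\la) = {\rm Id}$. It is entire in $\la$, has determinant one, and commutes with $\psi \mapsto \psi^*$ for real $\la$. For a common solution $\psi$,
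$$\Big| \frac{d}{dt} \int_y^{y+1} |\psi|^2 \Big| \lesssim \int_y^{y+1} (1 + |q_x|)|\psi|^2 \lesssim \int_y^{y+1} |\psi|^2.$$
With constants depending only on bounds for $|\la|$ and the energy, we deduce that
\begin{equation}
\label{eq:growth}
|\psi(x,t)| \le Ce^{C|t - t'|}\,|\psi(x,t')|, \qquad |M^{\pm1}(x,t,\la)| \le Ce^{C(|x| + |t|)}.
\end{equation}

For a general solution, we mollify the initial datum. The matrices $M$ are then locally bounded, with $M_x$ locally bounded and $M_t$ locally bounded in $L^\infty_tL^2_x$. A subsequence converges locally uniformly, and the limit has all the above properties. In the same way, the identities
\begin{equation}
\label{eq:laws}
n_t = -2J_x, \qquad J_t = -\partial_x\big( 2|q_x|^2 + 2n + n^2 - \tfrac12 n_{xx} \big)
\end{equation}
hold for any solution in the sense of distributions.

By \eqref{eq:growth}, square integrability near $\pm\infty$ is preserved in time. Hence $\Lambda(q(t))$ is constant. Moreover, for $\Im\la > 0$, there are non-vanishing holomorphic functions $m_\pm(x,t,\la)$ such that
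$$M \begin{pmatrix} 1 \\ f_+(0,0) \end{pmatrix} = m_+ \begin{pmatrix} 1 \\ f_+(x,t) \end{pmatrix}, \qquad M \begin{pmatrix} f_-(0,0) \\ 1 \end{pmatrix} = m_- \begin{pmatrix} f_-(x,t) \\ 1 \end{pmatrix}.$$
The product $m_+m_-(1 - f_+f_-)$ does not depend on $(x,t)$, since $\det M = 1$. By \eqref{eq:laxx} and \eqref{eq:laxt},
\begin{equation}
\label{eq:logm}
\partial_x \log m_+ = iz + \delta, \qquad \partial_t \log m_+ = -2\la(iz + \delta) - in + iq_xf_+.
\end{equation}

\begin{lemma}
\label{lem:aver}
Let $\Xi$ be continuous on $\R^2$. If $\Xi_x - c_1$ and $\Xi_t - c_2$ belong to $L^\infty_tL^2_x$ for some constants $c_1$ and $c_2$, then
$$|\Xi(x,t) - \Xi(0,0) - c_1x - c_2t| \lesssim (|x| + |t|)^{1/2}.$$
\end{lemma}

\begin{proof}
We may take $c_1 = c_2 = 0$. Let $R = |x| + |t|$. For $y \in [0,R]$, both $\Xi(x,t) - \Xi(y,t)$ and $\Xi(y,0) - \Xi(0,0)$ are $O(R^{1/2})$. The mean value of $\Xi(y,t) - \Xi(y,0)$ over $y \in [0,R]$ is $O(|t|R^{-1/2})$.
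\end{proof}

By \eqref{eq:schur}, $1 - f_+f_-$ is bounded away from zero when $\la$ is fixed. Lemmas \ref{lem:delta} and \ref{lem:aver} therefore give, for each $\la$ with $\Im\la > 0$,
\begin{equation}
\label{eq:lyap}
\log|m_\pm(x,t,\la)| = \mp\Im\big( z(x - 2\la t) \big) + O_\la\big( (1 + |x| + |t|)^{1/2} \big).
\end{equation}

\subsection{Dynamics of the centers}

\begin{proof}[Proof of Proposition \ref{prop:dyn}]
We let the eigenfunction evolve by \eqref{eq:laxt}, that is, $u_t = -2\la u_x - inu + iq_x\bar u$. Combining with \eqref{eq:u}, we find
$$\partial_t|u|^2 + \partial_x\big( 4\la|u|^2 + 2\Im(q\bar u^2) \big) = 0.$$
So $\|u\|_{L^2}$ is constant. The function $\tau := \int_{-\infty}^x |u|^2$ is of class $C^1$ on $\R^2$, and
\begin{equation}
\label{eq:tau}
\tau_t = -(4\la + 2B)\tau_x = -2\Big( \la + \Im\frac{u_x}{u} \Big)\tau_x.
\end{equation}
Here we use the notation of Lemma \ref{lem:alg} with $p = q(t)$. We have $q^1 = q - \beta$, where $\beta := u^2/\tau$, and
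\begin{align*}
\beta_t/\beta &= -4\la(i\la + Q) - 2in + 2iq_x\bar u/u + (4\la + 2B)s,\\
\beta_{xx}/\beta &= (2i\la - s)(2i\la + 2Q - s) + 2q_x\bar u/u + (2Q - s)(2A - s).
\end{align*}
Hence
$$i\beta_t + \beta_{xx} = 2n\beta + 2(Q - s)(2A - s)\beta = 2n\beta + 2s_xq^1.$$
Since $|q^1|^2 = |q|^2 - s_x$, the function $q^1$ solves \eqref{GP} in the sense of distributions. It is continuous and has constant finite energy, so it satisfies the Duhamel formula with a source in $L^\infty_tH^1_x$. Its difference with the solution issued from $q^1(0)$ is therefore locally bounded in $L^2$, and vanishes by the Gronwall lemma.

The center is defined by $\tau(a(t),t) = 1/2$. Its regularity and the formula for $a'$ follow from \eqref{eq:tau}, since $\Im(u_x/u) = \Im\delta$. By \eqref{eq:form}, $\Sigma = \log(\tau/(1 - \tau))$. Thus
$$\Sigma_x = \sigma, \qquad \Sigma_t = -2(\la + \Im\delta)\sigma.$$
The functions $\delta$ and $\sigma - 2\ka$ are bounded in $H^1$ uniformly in time, because $E(q^1)$ and $\Lambda(q^1)$ are constant. Lemma \ref{lem:aver} gives $\Sigma = 2\ka(x - 2\la t) + O((1 + |x| + |t|)^{1/2})$. Since $\Sigma(a(t),t) = 0$, the bound on $a(t)$ follows.
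\end{proof}

\section{Limit profiles}
\label{sec:limit}

We refer to \cite{Garnett} for the basic facts on Hardy spaces and on inner and outer functions.

\subsection{A Szeg\H{o} condition}

The next lemma adapts to our setting the argument of Deift and Killip \cite{DK}, in a local form in the spirit of \cite{Killip}.

\begin{lemma}
\label{lem:szego}
For $p \in \boE$, the functions $\log(1 - |f_\pm(0,\cdot)|^2)$ are locally integrable on $\R \setminus [-1,1]$.
\end{lemma}

\begin{proof}
It is enough to treat $f_+$. Let $I = [\la_-, \la_+] \subset \R \setminus [-1,1]$. On $I$, the boundary values of $z$ and $ig = \la - z$ are real, and $|g| < 1$.

For large $R$, let $p_R$ be the continuous function which equals $p$ on $(-\infty, R-1]$, is affine on $[R-1,R]$, and equals $p(R-1)/|p(R-1)|$ on $[R,\infty)$. The energies $E(p_R)$ are bounded. We use the quantities associated with $p_R$, and we set
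$$H_R(\la) := \int_0^R \Big( \delta - \frac{n + igJ}{2iz} \Big)\, dx.$$
By \eqref{eq:rho} and Lemma \ref{lem:delta}, $|H_R| \lesssim (\Im\la)^{-4}$ on the upper half-disc with diameter $I$, uniformly in $R$.

Since $f_+(R) = g\bar p_R(R)$, the Weyl solution and $H_R$ extend continuously to $I$. For $\la \in I$, the quantity $|\psi_1|^2(1 - |f_+|^2)$ does not depend on $x$, so that
$$\Re H_R = \log\Big| \frac{\psi_1(R)}{\psi_1(0)} \Big| = \frac12 \log\frac{1 - |f_+(0)|^2}{1 - |g|^2}.$$
Let $\Pi(\la) := (\la - \la_-)^4(\la_+ - \la)^4$. On the half-circle, $|\Pi| = |I|^4(\Im\la)^4$. The Cauchy theorem gives $|\int_I H_R\Pi| \lesssim 1$, whence
$$-\int_I \log\big( 1 - |f_+[p_R](0,\la)|^2 \big)\,\Pi(\la)\, d\la \lesssim 1.$$
As $R \to \infty$, $f_+[p_R]$ tends to $f_+[p]$ in the upper half-plane. Being bounded, it also converges weakly in $L^2(I)$. The left-hand side is a convex, lower semicontinuous functional of $f_+$, so the bound passes to the limit.
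\end{proof}

\subsection{Limit profiles are reflectionless}

\begin{proof}[Proof of Proposition \ref{prop:refl}]
By weak lower semicontinuity, $p \in \boE$. Since we may translate the points $x_k$, it suffices to consider $x = 0$. Set $R_k := |x_k| + |t_k|$. Up to a subsequence, $(x_k,t_k)/R_k \to (x_*,t_*) \neq (0,0)$.

We write $f_\pm^k$ and $m_\pm^k$ for the values at $(x_k,t_k)$, we write $f_\pm^0$ for the values at $(0,0)$, and we set $W_k := 1 - f_+^kf_-^k$. We fix a compact interval $I \subset \R \setminus [-1,1]$, and we denote by $\Delta$ the open disc with diameter $I$.

\medskip\noindent\textbf{Step 1.} \emph{Bounds on the real axis.} Almost everywhere on $I$,
$$m_+^km_-^kW_k = W_0, \qquad |m_\pm^k|^2(1 - |f_\pm^k|^2) = 1 - |f_\pm^0|^2.$$
Set $w := (1 - |f_+^0|^2)^{1/2}(1 - |f_-^0|^2)^{1/2}$. By Lemma \ref{lem:szego}, $\log w \in L^1(I)$. The above identities give $|m_\pm^k| \ge w$, and
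$$w^2|m_\pm^k|^2 \le (1 - |f_\mp^k|^2)\frac{|W_0|^2}{|W_k|^2} \le 4\Re\frac{1 + f_+^kf_-^k}{1 - f_+^kf_-^k}.$$
The right-hand side is the boundary value of a positive harmonic function, whose value at $\la = i$ is bounded by \eqref{eq:schur}. Hence $wm_\pm^k$ is bounded in $L^2(I)$, and $\log|m_\pm^k|$ is bounded in $L^1(I)$.

\medskip\noindent\textbf{Step 2.} \emph{Extraction of the phases.} For a positive function $F$ with $\log F \in L^1(I)$, let
$$O[F](\la) := \exp\Big( \frac1{i\pi}\int_I \frac{\log F(s)}{s - \la}\, ds \Big)$$
be the outer function with modulus $F$ on $I$ and $1$ on $\R \setminus I$. We write
$$m_\pm^k = e^{i\Theta_\pm^k}\, O[|m_\pm^k|].$$
By \eqref{eq:growth}, the harmonic function $\Im\Theta_\pm^k$ is $O(R_k)$ on the upper half of $\Delta$. Its boundary values vanish almost everywhere on $I$. By reflection, $\Theta_\pm^k$ extends holomorphically to $\Delta$, is real on $I$, and satisfies $|\Im\Theta_\pm^k| \lesssim R_k$.

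Let $\vartheta(\la) := z(x_* - 2\la t_*)$, continued from the upper half-plane to $\Delta$. By Step 1 and \eqref{eq:lyap}, $\Im\Theta_\pm^k/R_k \to \pm\Im\vartheta$ at each point of the upper half of $\Delta$. Since these harmonic functions are uniformly bounded on $\Delta$,
\begin{equation}
\label{eq:phase}
\frac{(\Theta_\pm^k)'}{R_k} \to \pm\vartheta' \quad \text{locally uniformly in } \Delta.
\end{equation}
The function $\vartheta$ is not constant, so $\vartheta'$ has finitely many zeros on $I$.

The function $W_k$ has positive real part, so it is outer. Since $|W_k| \le 2$ and $|W_k(i)| \gtrsim 1$, its logarithm $\log|W_k|$ is bounded in $L^1(\R, d\la/(1 + \la^2))$. Now $\Im(\Theta_+^k + \Theta_-^k)$ is the Poisson integral of $\mathbf 1_{\R \setminus I}\log|W_k/W_0|$. It is therefore locally bounded in $\Delta$, uniformly in $k$. Up to a subsequence, $e^{i(\Theta_+^k + \Theta_-^k)}$ converges locally uniformly in $\Delta$ to a function $\Gamma$, with $|\Gamma| = 1$ on the real axis.

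\medskip\noindent\textbf{Step 3.} \emph{Compactness of the amplitudes.} Set
$$Y_+^k := O[w|m_+^k|]\,(1, f_+^k), \qquad Y_-^k := O[w|m_-^k|]\,(f_-^k, 1).$$
By Step 1, $Y_\pm^k/(\la + i)$ is bounded in the Hardy space $H^2$ of the upper half-plane. Up to a subsequence, $Y_\pm^k$ converges pointwise in the half-plane and weakly in $L^2(I)$. The limits have the form
$$Y_+ = \alpha_+\,(1, f_+[p]), \qquad Y_- = \alpha_-\,(f_-[p], 1).$$
The $L^1$ bounds of Step 1 give $\alpha_\pm(i) \neq 0$. Hence $\alpha_\pm \neq 0$ almost everywhere on $I$.

Let $I'$ be a compact interval in the interior of $I$ on which $\vartheta' < 0$. We claim that
\begin{equation}
\label{eq:weak}
e^{2i\Theta_-^k}\,Y_-^k \rightharpoonup 0 \quad \text{in } L^2(I').
\end{equation}
By \eqref{eq:phase}, there is $y_0 > 0$ such that $\Im\Theta_-^k(s + iy) \ge cR_ky$ for $s \in I'$, $0 < y \le y_0$ and $k$ large. The $H^2$ bound gives $|Y_-^k(s + iy)| \lesssim y^{-1/2}$. For $[s_1,s_2] \subset I'$, we move the contour to the three other sides of the rectangle of height $y_0$ and obtain
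$$\Big| \int_{s_1}^{s_2} e^{2i\Theta_-^k}\,Y_-^k \Big| \lesssim \int_0^{y_0} e^{-2cR_ky}\, y^{-1/2}\, dy + y_0^{-1/2}e^{-2cR_ky_0} \to 0.$$
Since the sequence is bounded in $L^2(I')$, this proves \eqref{eq:weak}.

\medskip\noindent\textbf{Step 4.} \emph{End of the proof.} Since $|f_-^0| < 1$ almost everywhere on $I$, there are measurable functions $A_0$ and $B_0$ such that
$$(1, f_+^0) = A_0\,(f_-^0, 1)^* + B_0\,(f_-^0, 1).$$
We apply $M(x_k,t_k,\la)$ to this identity and multiply by $O[w]e^{i\Theta_-^k}$. This gives
$$e^{i(\Theta_+^k + \Theta_-^k)}\,Y_+^k = A_0\,\frac{O[w]}{\overline{O[w]}}\,(Y_-^k)^* + B_0\,e^{2i\Theta_-^k}\,Y_-^k.$$
We take weak limits on the subsets of $I'$ where $A_0$ and $B_0$ are bounded. By \eqref{eq:weak}, $\Gamma Y_+$ is a scalar multiple of $Y_-^*$ almost everywhere on $I'$. As $\Gamma\alpha_+ \neq 0$, this means that $f_+[p] = \overline{f_-[p]}$ on $I'$. On intervals where $\vartheta' > 0$, we exchange the roles of the signs $+$ and $-$. Since $I$ is arbitrary, the proof is complete.
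\end{proof}

\subsection{Rigidity}

The gluing of the two Weyl functions below is a classical device for reflectionless operators (see \cite{HMR}).

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
The map $\la(\zeta) = (\zeta + 1/\zeta)/2$ sends the lower half of the unit disc onto the upper half-plane. For $|\zeta| < 1$, we set
$$F(x,\zeta) := f_+(x,\la(\zeta)) \ \text{ if } \Im\zeta < 0, \qquad F(x,\zeta) := \overline{f_-(x,\la(\bar\zeta))} \ \text{ if } \Im\zeta > 0.$$
The boundary values agree almost everywhere on $(-1,1)$. By the Morera theorem, $F(x,\cdot)$ is holomorphic in the disc. It is bounded by $1$, and it extends holomorphically across the unit circle minus $\{\pm1\}$, with modulus one. So it is an inner function.

By \eqref{eq:ricc}, integrated in $x$, and analytic continuation,
$$F_x = \bar p - i(\zeta + 1/\zeta)F - pF^2.$$
Writing $F = \sum F_l(x)\zeta^l$, we obtain
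\begin{equation}
\label{eq:coef}
F_0 = 0, \qquad F_1 = -i\bar p, \qquad F_1' = -iF_2, \qquad F_2' = -i(F_1 + F_3) - pF_1^2.
\end{equation}

For $0 < \phi < \pi$, the number $\cos\phi$ is an eigenvalue if and only if $F(e^{i\phi}) = F(e^{-i\phi})$. The function $\arg F(e^{i\phi}) - \arg F(e^{-i\phi})$ is strictly increasing. Each zero of $F$ contributes $2\pi$ to its total variation, and a singular inner factor at $\pm1$ would contribute $+\infty$. As $\Lambda(p)$ is finite, $F$ is a finite Blaschke product, of degree $\#\Lambda(p) + 1$.

If the degree is one, then $|p| = 1$ and $F_2 = 0$, so $p$ is constant by \eqref{eq:coef}. If the degree is two, then $|p| < 1$ and
$$F = -i\zeta\,\frac{\bar p + \omega\zeta}{1 + p\omega\zeta}, \qquad |\omega(x)| = 1.$$
In this case $F_2 = -i\omega(1 - |p|^2)$ and $F_3 = ip\omega^2(1 - |p|^2)$. The third equation in \eqref{eq:coef} gives $p' = i\bar\omega(1 - |p|^2)$, and the fourth then reduces to $\omega' = 0$. So $P := -i\omega p$ satisfies $P' = 1 - |P|^2$ and $|P| < 1$. It follows that $P = U_\mu(\cdot - a)$ for some $\mu$ and $a$. Since $\mu \in \Lambda(p)$, we have $\mu = \la$.
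\end{proof}

\section{Escape of the energy}
\label{sec:escape}

\subsection{A conserved approximation of the energy density}

We take $\la = iK$, with $K \ge 1$, and we consider the density $\rho = \rho_K$ of \eqref{eq:rho} for $p = q(t)$. By \eqref{eq:logm} and \eqref{eq:laws}, $\partial_t(2iz\delta - n - igJ) = \partial_x\boF$, where
$$\boF := 2iz(-2\la\delta - in + iq_xf_+) + 2J + ig\big( 2|q_x|^2 + 2n + n^2 - \tfrac12 n_{xx} \big).$$
We substitute \eqref{eq:rho} and $q_xf_+ = q_xh + igJ + gn_x/2$. The undifferentiated terms which are linear in $n$ and $J$ cancel, because $ig = \la - z$ and $\la^2 - z^2 = 1$. With $l := gn/2 - \delta$, we are left with
\begin{equation}
\label{eq:cons}
\partial_t(\rho + l_x) = \partial_x\Big( \boF_0 - (2\la l + zgn)_x - \frac{ig}{2}n_{xx} \Big),
\end{equation}
where
$$\boF_0 := -2\la\rho - 2zq_xh + ig(2|q_x|^2 + n^2), \qquad |\rho| + |\boF_0| \le C_K\big( e(q) + |\delta|^2 \big).$$
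The functions $l$, $n$ and $\delta$ are bounded in $L^\infty_tL^2_x$. Testing \eqref{eq:cons} against cut-offs $\chi(x/R)$ and letting $R \to \infty$, we see that $\int_\R\rho_K$ is constant in time.

\begin{lemma}
\label{lem:tight}
Let $P_K := 2K(2K - \partial_x)^{-1}$. As $K \to \infty$,
$$\sup_{t \in \R} \Big( \|(1 - P_K)\bar q_x\|_{L^2} + \|e(q) + 4K^2\rho_K\|_{L^1} \Big) \to 0.$$
\end{lemma}

\begin{proof}
Here $g = K - \sqrt{K^2 + 1} = -1/(2K) + O(K^{-3})$. By \eqref{eq:ricc}, the function $h \in H^1$ solves
$$(2K - \partial_x)h = g\bar q_x + g^2n\bar q + qh(f_+ + g\bar q).$$
For large $K$, it follows that $\|h\|_{L^2} \lesssim K^{-2}$, and then that $-4K^2h = P_K\bar q_x + O(1/K)$ in $L^2$. Since $\delta = qh + gn$, we also have $2K\delta = -n + O(1/K)$ in $L^2$. Therefore, uniformly in time,
\begin{equation}
\label{eq:approx}
-4K^2\rho_K = q_xP_K\bar q_x + n^2 + O(1/K) \quad \text{in } L^1.
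\end{equation}
The symbol of $P_K$ satisfies $|1 - P_K|^2 = 1 - \Re P_K$. Hence
$$\|(1 - P_K)\bar q_x\|_{L^2}^2 = E(q) + 4K^2\Re\int_\R\rho_K + O(1/K).$$
The first two terms on the right are conserved, and at $t = 0$ the left-hand side tends to $0$. This gives the first limit. The second one follows from \eqref{eq:approx}.
\end{proof}

\subsection{Monotonicity of the momentum and conclusion}

\begin{proof}[Proof of Proposition \ref{prop:escape}]
For fixed $K$, the function $P_K\bar q_x$ is bounded in $H^1$ uniformly in time. Assertion (i) therefore follows from Lemma \ref{lem:tight} and the Rellich theorem.

For (ii), choose compact intervals $V \subset V' \subset V'' \subset (-2,2)$, each in the interior of the next, such that $V''$ contains no speed $2\la_j$.

\medskip\noindent\textbf{Step 1.} \emph{We have}
\begin{equation}
\label{eq:virial}
\int_1^\infty \Big( \int_{tV'} e(q(t)) \Big) \frac{dt}{t} < \infty.
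\end{equation}
Let $\chi$ be smooth and non-decreasing, with $\chi'$ supported in $V''$ and $\chi' \ge 1$ on $V'$. If $0 \in \Lambda(q_0)$, then $0 \notin V''$, and we subtract a constant so that $\chi$ vanishes near $0$. By Corollary \ref{cor:dich} and Proposition \ref{prop:dyn}, $|q| \to 1$ uniformly on $tV''$. For the same reasons, $|q| \ge c > 0$ on the support of $\chi(\cdot/t)$ for large $t$, since the black soliton is the only limit profile with a zero.

Where $q \neq 0$, the momentum density $P := nJ/|q|^2 = J - \partial_x\arg q$ satisfies
$$P_t = -\partial_x\Big( \Pi - \frac12\big( n - \log(1 + n) \big)_{xx} \Big), \qquad \Pi := 2|q_x|^2 + n^2 + \Re\Big( \frac{q_x^2}{q^2} \Big).$$
This follows from \eqref{eq:laws} and $\partial_t\arg q = \Re(q_{xx}/q) - 2n$ for smooth solutions, and by approximation in general. Thus, for large $t$,
$$\frac{d}{dt}\int_\R \chi\Big( \frac xt \Big)P = \frac1t\int_\R \chi'\Big( \frac xt \Big)\Big( \Pi - \frac xtP \Big) + O(t^{-3}).$$
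Let $v := \max_{V''}|\cdot| < 2$. On $tV''$, we have $\Pi \ge (1 - o(1))e(q)$ and $|P| \le (\frac12 + o(1))e(q)$. Hence $\Pi - xP/t \ge (1 - v/2 - o(1))e(q)$. Since $\int\chi(x/t)P$ is bounded, \eqref{eq:virial} follows.

\medskip\noindent\textbf{Step 2.} \emph{End of the proof.} Let now $\chi \ge 0$ be smooth, equal to $1$ on $V$, and supported in the interior of $V'$. Fix $K$. By Lemma \ref{lem:delta},
$$\int_{t\,{\rm supp}\,\chi}\big( |\rho| + |\boF_0| \big) \le C_K\int_{tV'}e(q) + C_Ke^{-ct}.$$
Set $X(t) := \int\chi(x/t)(\rho + l_x)\,dx$, so that $X(t) = \int\chi(x/t)\rho + O(t^{-1/2})$. We use \eqref{eq:cons} and move all the derivatives of $l$ and $n$ onto the cut-off. This gives
$$|X'(t)| \le \frac{C_K}{t}\int_{tV'}e(q) + C_Kt^{-3/2}.$$
By \eqref{eq:virial}, $X(t)$ has a limit. This limit is $0$, because \eqref{eq:virial} also shows that $\int_{tV'}e(q)$ tends to $0$ along a sequence of times. Consequently,
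$$\limsup_{t \to +\infty}\int_{tV}e(q) \le \|\chi\|_{L^\infty}\,\sup_{t}\|e(q) + 4K^2\rho_K\|_{L^1}.$$
We let $K \to \infty$ and conclude by Lemma \ref{lem:tight}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKV} R.~Badreddine, R.~Killip, and M.~Vi\c{s}an. Asymptotic stability of Benjamin-Ono multisolitons in $L^2(\R)$. arXiv:2606.12951, 2026.

\bibitem{Bert} J.~Berthoumieu. Orbital stability of a chain of dark solitons for general nonintegrable Schr\"odinger equations with non-zero condition at infinity. 2025.

\bibitem{BGSS} F.~B\'ethuel, P.~Gravejat, J.-C. Saut, and D.~Smets. Orbital stability of the black soliton for the Gross-Pitaevskii equation. \emph{Indiana Univ. Math. J.}, 57:2611--2642, 2008.

\bibitem{BGS14} F.~B\'ethuel, P.~Gravejat, and D.~Smets. Stability in the energy space for chains of solitons of the one-dimensional Gross-Pitaevskii equation. \emph{Ann. Inst. Fourier}, 64:19--70, 2014.

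\bibitem{BGS15} F.~B\'ethuel, P.~Gravejat, and D.~Smets. Asymptotic stability in the energy space for dark solitons of the Gross-Pitaevskii equation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 48:1327--1381, 2015.

\bibitem{BP} S.V. Breimesser and D.B. Pearson. Asymptotic value distribution for solutions of the Schr\"odinger equation. \emph{Math. Phys. Anal. Geom.}, 3:385--403, 2000.

\bibitem{CJ} S.~Cuccagna and R.~Jenkins. On the asymptotic stability of $N$-soliton solutions of the defocusing nonlinear Schr\"odinger equation. \emph{Commun. Math. Phys.}, 343:921--969, 2016.

\bibitem{DK} P.~Deift and R.~Killip. On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials. \emph{Commun. Math. Phys.}, 203:341--347, 1999.

\bibitem{DZ} P.~Deift and X.~Zhou. A steepest descent method for oscillatory Riemann-Hilbert problems. \emph{Ann. of Math.}, 137:295--368, 1993.

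\bibitem{Gallo} C.~Gallo. Schr\"odinger group on Zhidkov spaces. \emph{Adv. Differential Equations}, 9:509--538, 2004.

\bibitem{Garnett} J.B. Garnett. \emph{Bounded analytic functions}. Academic Press, 1981.

\bibitem{GGM} L.~Gassot, P.~G\'erard, and P.D. Miller. A proof of the soliton resolution conjecture for the Benjamin-Ono equation. arXiv:2601.10488, 2026.

\bibitem{Gerard} P.~G\'erard. The Cauchy problem for the Gross-Pitaevskii equation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 23:765--779, 2006.

\bibitem{GZ} P.~G\'erard and Z.~Zhang. Orbital stability of traveling waves for the one-dimensional Gross-Pitaevskii equation. \emph{J. Math. Pures Appl.}, 91:178--210, 2009.

\bibitem{GS} P.~Gravejat and D.~Smets. Asymptotic stability of the black soliton for the Gross-Pitaevskii equation. \emph{Proc. Lond. Math. Soc.}, 111:305--353, 2015.

\bibitem{HM} J.~Holmer and N.~Malik. Direct virial estimates and asymptotic stability of gray solitons. arXiv:2611.40174, 2026.

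\bibitem{HMR} I.~Hur, M.~McBride, and C.~Remling. The Marchenko representation of reflectionless Jacobi and Schr\"odinger operators. \emph{Trans. Amer. Math. Soc.}, 368:1251--1270, 2016.

\bibitem{Kato} T.~Kato. \emph{Perturbation theory for linear operators}. Springer, 1966.

\bibitem{Killip} R.~Killip. Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum. \emph{Int. Math. Res. Not.}, 2002:2029--2061.

\bibitem{KV19} R.~Killip and M.~Vi\c{s}an. KdV is well-posed in $H^{-1}$. \emph{Ann. of Math.}, 190:249--305, 2019.

\bibitem{KV22} R.~Killip and M.~Vi\c{s}an. Orbital stability of KdV multisolitons in $H^{-1}$. \emph{Commun. Math. Phys.}, 389:1445--1473, 2022.

\bibitem{KL} H.~Koch and X.~Liao. Conserved energies for the one dimensional Gross-Pitaevskii equation. arXiv:1801.08386; and low regularity case, arXiv:2204.06293.

\bibitem{KT} H.~Koch and D.~Tataru. Multisolitons for the cubic NLS in 1-d and their stability. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 140, 2024.

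\bibitem{Kotani} S.~Kotani. On limit set of KdV flow: an extension of Remling theorem. arXiv:1304.6785, 2013.

\bibitem{Lin} Z.~Lin. Stability and instability of traveling solitonic bubbles. \emph{Adv. Differential Equations}, 7:897--918, 2002.

\bibitem{MP} T.~Mizumachi and D.~Pelinovsky. B\"acklund transformation and $L^2$-stability of NLS solitons. arXiv:1011.5922, 2010.

\bibitem{Remling} C.~Remling. The absolutely continuous spectrum of Jacobi matrices. \emph{Ann. of Math.}, 174:125--171, 2011.

\bibitem{Teschl} G.~Teschl. Deforming the point spectra of one-dimensional Dirac operators. \emph{Proc. Amer. Math. Soc.}, 126:2873--2881, 1998.

\bibitem{Vart} A.H. Vartanian. Long-time asymptotics of solutions to the Cauchy problem for the defocusing nonlinear Schr\"odinger equation with finite-density initial data. II. \emph{Math. Phys. Anal. Geom.}, 5:319--413, 2002.

\bibitem{Weidmann} J.~Weidmann. \emph{Spectral theory of ordinary differential operators}. Lecture Notes in Mathematics 1258, Springer, 1987.

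\bibitem{ZS} V.E. Zakharov and A.B. Shabat. Interaction between solitons in a stable medium. \emph{Sov. Phys. JETP}, 37:823--828, 1973.

\bibitem{Zhidkov} P.E. Zhidkov. \emph{Korteweg-de Vries and nonlinear Schr\"odinger equations: qualitative theory}. Lecture Notes in Mathematics 1756, Springer, 2001.

\end{thebibliography}

\end{document}
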